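\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[english]{babel}

\def\C{\mathbb{C}} \def\P{\mathbb{P}} \def\Z{\mathbb{Z}}
\def\l{\lambda} \def\G{\mathcal{G}_{2}} \def\M{\mathcal{M}}
\def\GL{\mathrm{GL}} \def\PGL{\mathrm{PGL}} \def\Hom{\mathrm{Hom}}
\def\<{\langle} \def\>{\rangle}
\def\bx{\hspace*{\fill}$\Box$\vspace{1ex}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Adapted frames and the rationality of moduli spaces of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The group $\PGL_n(\C)$ acts on the hypersurfaces of degree $d$ in $\P^{n-1}$. We prove that
the quotient is rational for every $n\geqslant3$ and every $d$ prime to $n$ above an
explicit bound, which is $4n+1$ for odd $d$. For plane curves, we settle the open degrees
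$11$, $20$, $23$, $26$ and $32$.

The same method shows that rationality and stable rationality coincide for the quotients of
all but finitely many self-dual irreducible representations of a simple group. In
particular, all but finitely many representations of $\G$ without trivial summands have a
rational field of invariants.
\end{abstract}

\noindent
Mathematics Subject Classification 2020: 13A50, 14E08, 14J70, 14L30, 20G41.\\
Keywords: Rationality, field of invariants, moduli space, hypersurface, covariant, normal
form, Cayley triple.

\section{Introduction}

A finitely generated extension $K$ of $\C$ is \emph{rational} if it is purely
transcendental, and \emph{stably rational} if $K(t_1,\ldots,t_N)$ is rational for some $N$.
A variety has either property if its function field does. For a representation $V$ of an
algebraic group $\Gamma$, rationality of $\C(V)^\Gamma$ means that the general orbits can be
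parametrised birationally by free parameters. Deciding when this is possible is the
rationality problem of invariant theory (see \cite{dol87}, \cite{cts}).

The classical instance is the action of $\GL_n(\C)$ on the forms of degree $d$ in $n$
variables. Its field of invariants is the function field of the moduli space $\M_{n,d}$ of
hypersurfaces of degree $d$ in $\P^{n-1}$. All the spaces $\M_{2,d}$ are rational (Katsylo
\cite{kat84}, Bogomolov and Katsylo \cite{bk}). For plane curves, infinite families of
degrees were treated by Shepherd-Barron \cite{sb} and Katsylo \cite{kat88}, and all large
degrees by B\"ohning and von Bothmer \cite{bb}. Computer calculations then led to the
following result.

\begin{prop}\label{known} \cite{bbk}
The space $\M_{3,d}$ is rational, except possibly for
$d=6$, $7$, $8$, $11$, $12$, $14$, $15$, $16$, $18$, $20$, $23$, $24$, $26$, $32$, $48$.
\end{prop}

Much less is known for $n\geqslant4$. The moduli space of cubic surfaces is rational, and
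$\M_{n,d}$ is stably rational when $d$ is prime to $n$. Bounds for the number of variables
that must be adjoined to the invariant fields of the classical groups and of $\G$ are given
in \cite{bbb}. To our knowledge, there is no $n\geqslant4$ for which $\M_{n,d}$ was known to
be rational for infinitely many $d$. We prove this for every $n$.

\begin{thm}\label{main}
Let $n\geqslant3$, and let $d$ be prime to $n$. Then $\M_{n,d}$ is rational in each of the
following cases.
\begin{enumerate}
\item $d$ is odd and $d\geqslant4n+1$.
\item $d$ is even and $d\geqslant3n(n+1)+2$.
\item $n=3$, and either $d$ is odd and $d\geqslant11$, or $d$ is even and $d\geqslant20$.
\end{enumerate}
\end{thm}

For example, the moduli space of surfaces in $\P^3$ of any odd degree $d\geqslant17$ is
rational. The third part removes $11$, $20$, $23$, $26$ and $32$ from the list in
Proposition~\ref{known}. No computer calculations are used.

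An action is \emph{generically free} if the stabilisers are trivial on a dense open set. A
connected algebraic group is called \emph{simple} if its Lie algebra is.

\begin{thm}\label{selfdual}
Let $G$ be a simple group such that $\C(U)^G$ is stably rational for some generically free
$G$-module $U$. Then $\C(V)^G$ is rational for all but finitely many faithful irreducible
self-dual $G$-modules $V$.

For $G=\G$, the field $\C(V)^G$ is rational for all but finitely many modules $V$ without
trivial summands, irreducible or not.
\end{thm}

The hypothesis holds for the symplectic and special orthogonal groups \cite{bbb}. Outside
the types $A_l$ $(l\geqslant2)$, $D_{2l+1}$ and $E_6$, every irreducible module is
self-dual. We do not determine the finite sets of exceptions. Nor does Theorem~\ref{main}
say anything about degrees having a common factor with $n$.

Our method resembles Darp\"o's solution \cite{darpo} of the normal form problem for
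symmetric $7\times7$-matrices under $\G$. That solution has two stages. First a frame, given by a Cayley
triple, is adapted to the matrix; for a general matrix it is determined up to signs. Then
the entries of the matrix in this frame are taken as invariants, and the signs are fixed by
normalising these same entries. Our procedure is birational and also has two stages. The
frame is adapted to a covariant $q(v)$ of the vector $v$, which determines it up to the
centre of the group. The remaining ambiguity is removed by means of the coordinates of $v$
in that frame.

Fibring a representation by a covariant that is affine along a large subspace is the method
of Shepherd-Barron \cite{sb}, also used in \cite{bb}. There the covariant itself has to
detect the centre, and the main difficulty is to verify its non-degeneracy. The second stage
above costs only linear equations, and it frees us from that requirement. We can therefore
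use the simplest transvectant, whose non-degeneracy is a matter of interpolation.

Section~\ref{frames} contains the general criterion. Theorem~\ref{main} is proved in
Section~\ref{hyper}, and Theorem~\ref{selfdual} in Section~\ref{dual}.

We use the following conventions. Groups are reductive and modules are finite-dimensional
and algebraic, all over $\C$. In particular, $\G$ denotes the complex group. Modules are
counted up to isomorphism. We use freely that $\C(V)^\Gamma$ is rational when $\Gamma$ acts
by diagonal matrices: it is then generated by a basis of the lattice of invariant Laurent
monomials.

\section{Adapted frames}\label{frames}

Let $X$ be a generically free $\Gamma$-module, and set $F=\C(X)$ and $K=F^\Gamma$. For any
$\Gamma$-module $U$, the equivariant rational maps from $X$ to $U$ form a $K$-vector space
$U_K=(U\otimes F)^\Gamma$. The following is known as the no-name lemma.

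\begin{lma}\label{noname} (See \cite{bk}, \cite{cts}.)
\begin{enumerate}
\item The natural map $U_K\otimes_KF\to U\otimes F$ is bijective.
\item The field $\C(X\oplus U)^\Gamma$ is purely transcendental over $K$, of degree $\dim U$.
\end{enumerate}
\end{lma}

Thus a basis of $U_K$ is a frame in $U$, depending equivariantly on a general point of $X$.
Since $K$ is infinite, $U_K$ is Zariski dense in $U\otimes F$. A $\Gamma$-stable
$F$-subspace of $U\otimes F$ is spanned by elements of $U_K$, because its reduced echelon
basis with respect to a frame is invariant. By the second part, stable rationality of $K$
does not depend on the choice of $X$.

The model for what follows is the well-known case of three vectors under $\G$. Let $V_7$ be
the complexification of Euclidean $7$-space with its vector product. A \emph{Cayley triple}
is a triple $(u,v,z)\in V_7^3$ for which $u,v,uv,z$ are orthonormal. The group $\G$ acts
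simply transitively on the Cayley triples. This is \cite[Proposition~2.3]{darpo}; the
multiplication table on which its proof rests follows from polynomial identities, and so
remains valid over $\C$.

\begin{lma}\label{g2}
If $X$ is a generically free $\G$-module, then $K(t_1,\ldots,t_{21})$ is rational.
\end{lma}

\textit{Proof:} By Gram--Schmidt orthogonalisation, a general element of $V_7^3$ can be
written as
\[
(\alpha u,\;\beta_1u+\beta_2v,\;\gamma_1u+\gamma_2v+\gamma_3uv+\gamma_4z),
\]
with a Cayley triple $(u,v,z)$ that is unique up to three signs. By simple transitivity, the
general $\G$-orbits in $V_7^3$ correspond to the general orbits of $(\Z/2)^3$, acting
diagonally and faithfully on the seven coefficients. Hence $V_7^3$ is generically free, and
its field of invariants is rational. Now apply Lemma~\ref{noname} to each of the two
summands of $X\oplus V_7^3$. \bx

We turn to the two-stage construction. Let $V$, $W$ and $W'$ be $\Gamma$-modules such that
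$X=W\oplus W'$ is generically free. Let $q:V\to W$ be an equivariant polynomial map, and
$\Phi:W^\circ\to\Hom(V,W')$ an equivariant morphism on a non-empty $\Gamma$-stable open set
$W^\circ\subset W$. Consider the equivariant map
\[
\psi:q^{-1}(W^\circ)\to X,\quad v\mapsto\big(q(v),\,\Phi(q(v))v\big).
\]
Its second component records some coordinates of $v$ in a frame adapted to $q(v)$.

The identity map of $X$ is an element $(w,w')$ of $X_K$. The map $q$ induces a polynomial
map $V_K\to W_K$, and $\Phi(w)$ is a $K$-linear map $V_K\to W'_K$. Set
\[
A=\{v\in V_K\mid\Phi(w)v=w'\}.
\]

\begin{prop}\label{crit}
Suppose that $\Phi(w)$ is surjective, and that $\ker\Phi(w)$ has a subspace $L$ with the
following properties.
\begin{enumerate}
\item The map $q$ is affine on every coset of $L$ in $A$.
\item At least one of these cosets is mapped onto $W_K$.
\end{enumerate}
Then $V$ is generically free, and $\C(V)^\Gamma$ is purely transcendental over $K$, of degree
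$\dim V-\dim X$.
\end{prop}

\textit{Proof:} Let $\rho=\dim W$. On shrinking $L$, we may assume that $\dim L=\rho$. Choose
$v_0\in A$, and a basis $e_1,\ldots,e_N$ of $\ker\Phi(w)$ whose first $\rho$ members span
$L$. Write the points of $A$ as $v_0+\sum t_ie_i$, and put $t'=(t_1,\ldots,t_\rho)$ and
$t''=(t_{\rho+1},\ldots,t_N)$. In a basis of $W_K$, the equation $q(v)=w$ on $A$ reads
\begin{equation}\label{lin}
a(t'')+M(t'')\,t'=w.
\end{equation}
Here the vector $a$ and the square matrix $M$ have entries in $K[t'']$, and $\det M\neq0$.

The generic fibre $Y$ of $\psi$ is the subscheme of $V\otimes F$ given by $q(v)=w$ and
$\Phi(w)v=w'$, that is, by (\ref{lin}). Its open part where $\det M\neq0$ is mapped by $t''$
isomorphically onto a non-empty open subset of an affine space over $F$. In particular $Y$
is non-empty. So $\psi$ is dominant, and $V$ is generically free. Being the generic fibre of
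a dominant morphism of irreducible varieties, $Y$ is integral with function field $\C(V)$.
Hence $\C(V)=F(t'')$, where the $N-\rho=\dim V-\dim X$ elements of $t''$ are algebraically
independent over $F$.

As functions on $V$, the $t_i$ are defined by
\[
v=v_0(\psi(v))+\sum_it_i(v)\,e_i(\psi(v)),
\]
so they are invariant. Write an element of $F(t'')$ in lowest terms, with the leading
coefficient of the denominator equal to $1$. By uniqueness of this expression, the element
is invariant if and only if all coefficients are. Thus $\C(V)^\Gamma=K(t'')$. \bx

\section{Hypersurfaces}\label{hyper}

In this section $E$ is a vector space of dimension $n\geqslant3$, with a fixed determinant
$[a_1,\ldots,a_n]$. The elements of $S^k=S^kE$ are viewed as forms on $E^\ast$. The degree
$d\geqslant2n$ is prime to $n$. We write
\[
d=r+e\quad\mbox{with $r$ even and }e\in\{1,2\},\qquad m=\frac r2+e+1,
\]
and $d=k_0+nc$ with $0<k_0<n$. The group $\Gamma=\GL(E)/\mu_d$ acts on
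\[
V=S^d,\qquad W=S^{ne}\otimes{\det}^{r},\qquad W'=\Lambda^{k_0}E\otimes{\det}^{c},
\]
and $\C(V)^\Gamma$ is the function field of $\M_{n,d}$. A scalar $t$ acts as $t^d$ on both
$V$ and $W'$. Therefore $\Hom(V,W')$ is a module for $\PGL(E)$.

The transvectant $T:V^n\to W$ is the multilinear map determined by
\begin{equation}\label{T}
T(a_1^d,\ldots,a_n^d)=[a_1,\ldots,a_n]^r\,a_1^e\cdots a_n^e\qquad(a_i\in E).
\end{equation}
It is equivariant, and it is symmetric since $r$ is even. We set $q(f)=T(f,\ldots,f)$. For
$0\neq x\in E$ and $f\in V$, define
\[
L_x=x^mS^{d-m}\subset V,\qquad T_f:V\to W,\;\;l\mapsto T(l,f,\ldots,f).
\]

For $0\neq p\in E^\ast$, let $P_p:V\to S^e$ be the linear map with $P_p(a^d)=a(p)^ra^e$. It
is a non-zero multiple of the $r$th derivative in the direction $p$. So its kernel consists
of the forms having multiplicity at least $e+1$ at $p$.

Let $\l_1,\ldots,\l_s\in E$, with $s\geqslant n$, be \emph{in general position}, meaning that
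any $n$ of them are independent. For a set $J=\{j_2,\ldots,j_n\}$ of $n-1$ indices, put
$\l_J=\prod_{j\in J}\l_j$, and define $p_J\in E^\ast$, up to sign, by
$a(p_J)=[a,\l_{j_2},\ldots,\l_{j_n}]$. Then $\l_j(p_J)=0$ precisely when $j\in J$. By
(\ref{T}),
\begin{equation}\label{sum}
T_f(l)=(n-1)!\sum_J\l_J^e\,P_{p_J}(l)\qquad\mbox{for }f=\l_1^d+\cdots+\l_s^d.
\end{equation}
The next lemma uses the interpolation scheme of Chung and Yao \cite{cy} for the points $p_J$.

\begin{lma}\label{interp}
\begin{enumerate}
\item If $l,l'\in L_x$, then $T(l,l',f_3,\ldots,f_n)=0$ for all $f_i\in V$. Consequently,
$q(f+l)=q(f)+nT_f(l)$ and $T_{f+l}(l')=T_f(l')$.
\item Let $f$ be as in (\ref{sum}), and suppose that $x(p_J)\neq0$ for all $J$. If
$r\geqslant2(e+1)(s-n+2)$, then $T_f(L_x)=\sum_J\l_J^eS^e$.
\end{enumerate}
\end{lma}

\textit{Proof:} 1. Extend $x$ to a basis of $E$, and let $\xi_i$ be the coefficient of $x$ in
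$a_i$. Up to non-zero factors, the values of $T$ on monomials are the coefficients of the
right hand side of (\ref{T}), seen as a polynomial in the coordinates of the $a_i$. The
determinant has total degree $1$ in $(\xi_1,\xi_2)$. So this polynomial has total degree at
most $r+2e$ in $(\xi_1,\xi_2)$. Two monomials in $L_x$ correspond to a term of degree at
least $2m>r+2e$, and hence give zero.

2. One inclusion is clear from (\ref{sum}). For the other, fix $J$ and set
\[
g=x^{\,r-(e+1)(s-n+1)}\prod_{j\notin J}\l_j^{e+1}\in S^r.
\]
By the assumption on $r$, the exponent of $x$ is at least $m$, so $gS^e\subset L_x$. The form
$g$ has multiplicity at least $e+1$ at each $p_{J'}$ with $J'\neq J$. Thus
\[
T_f(gu)=(n-1)!\,\l_J^eP_{p_J}(gu)\qquad\mbox{for }u\in S^e.
\]
Since $g(p_J)\neq0$, and a non-zero $u$ has multiplicity at most $e$ at $p_J$, the
endomorphism $u\mapsto P_{p_J}(gu)$ of $S^e$ is injective. Hence it is bijective. \bx

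Let $W^\circ\subset W$ be the set of forms defining smooth hypersurfaces. The variety
$\P(W^\circ)$ is affine, and $\PGL(E)$ acts on it with finite stabilisers
\cite[Chapter~4, \S2]{git}. In particular, all orbits in it are closed.

\begin{prop}\label{reduce}
Suppose there are $w_0\in W^\circ$, a map $\Phi_0\in\Hom(V,W')$ fixed by the stabiliser of
$[w_0]$ in $\PGL(E)$, and elements $x\neq0$ and $f$ such that
\[
(T_f,\Phi_0):L_x\to W\oplus W'
\]
is surjective. Then $\M_{n,d}$ is rational.
\end{prop}

\textit{Proof:} First we check that $X=W\oplus W'$ is generically free. The stabiliser in
$\PGL(E)$ of a point of $\P(W^\circ)$ is finite and acts faithfully on $\P(W')$. So it acts
freely on a dense open subset of $\P(W')$. An element of $\GL(E)$ fixing a general point of
$X$ is therefore a scalar $t$, and its action on $W'$ shows that $t^d=1$.

The map $g[w_0]\mapsto g\Phi_0$ is a morphism on a closed orbit in $\P(W^\circ)$. Extend it
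to $\P(W^\circ)$ and apply the Reynolds operator. This gives an equivariant morphism
$\Phi:W^\circ\to\Hom(V,W')$ with $\Phi(w_0)=\Phi_0$. We now use the notation of
Section~\ref{frames}.

Since $n$ is prime to $d$, there is a $b\geqslant0$ such that $d$ divides $1+nb$. Then
$E'=E\otimes{\det}^b$ is a $\Gamma$-module. By hypothesis, some maximal minor of the linear
map
\[
S^{d-m}\to W\oplus W',\quad h\mapsto\big(T_f(x^mh),\,\Phi(w)(x^mh)\big)
\]
is a non-zero function of $(w,x,f)$. With $w$ the generic point, this minor is a non-zero
polynomial in $(x,f)$ over $F$. By Zariski density it is non-zero at some point
$(x,f)\in E'_K\times V_K$.

For this $x$, the subspace $x^m(S^{d-m}\otimes F)$ of $V\otimes F$ is $\Gamma$-stable. It is
thus spanned by a subspace $\tilde L\subset V_K$, and $(T_f,\Phi(w))$ maps $\tilde L$ onto
$W_K\oplus W'_K$. After adding an element of $\tilde L$ to $f$, we may assume that $f\in A$.
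By Lemma~\ref{interp}:1, this does not change $T_f$ on $\tilde L$. By the same lemma,
$L=\tilde L\cap\ker\Phi(w)$ satisfies both conditions of Proposition~\ref{crit}. Hence
$\C(V)^\Gamma$ is purely transcendental over $K$, of degree $\dim V-\dim X$.

This degree is at least $n^2$. Indeed, $\dim X\leqslant\dim L_x$, and for independent
$x,y,z\in E$, the $n^2$ monomials $x^iy^jz^{d-i-j}$ with $0\leqslant i,j<n$ are independent
modulo $L_x$, since $m>n$.

It remains to see that $K(t_1,\ldots,t_{n^2})$ is rational. By Lemma~\ref{noname}, this is
the field of invariants of $X\oplus(E')^n$. The endomorphism $g\mapsto(\det g)^bg$ of
$\GL(E)$ is surjective with finite central kernel. So $\Gamma$ is transitive on the bases of
$E'$, and the stabiliser $C$ of a basis is a finite group of scalars. The field in question
is then isomorphic to $\C(X)^C$, which is rational as $C$ acts diagonally. \bx

Except when $ne=3$, the choice of $\Phi_0$ is a matter of counting dimensions.

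\begin{lma}\label{count}
Suppose that $ne\geqslant4$, that $\frac r2-1>ne$, and that $T_f(L_x)=W$ for some $x$ and
$f$. Then $\M_{n,d}$ is rational.
\end{lma}

\textit{Proof:} A general hypersurface of degree at least $4$ in $\P^{n-1}$ has trivial
stabiliser in $\PGL(E)$ (see \cite{poonen}). With such a $w_0$, any $\Phi_0$ is allowed in
Proposition~\ref{reduce}. Since $d-m=\frac r2-1>ne$, the kernel of $T_f$ on $L_x$ has
dimension at least
\[
\dim S^{ne+1}-\dim S^{ne}=\binom{ne+n-1}{n-2}\geqslant\binom{2n-1}{n-2}.
\]
By Vandermonde's identity, the last number is at least $\binom nk$ for
$0\leqslant k\leqslant n-2$. As $\binom n{n-1}=\binom n1$, it is at least $\dim W'$. So we
can choose $\Phi_0$ to map this kernel onto $W'$. \bx

The following three propositions together give Theorem~\ref{main}.

\subsection{The general case}

\begin{prop}\label{general}
The space $\M_{n,d}$ is rational if $d$ is odd, $n\geqslant4$ and $d\geqslant4n+1$, and also
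if $d$ is even and $d\geqslant3n(n+1)+2$.
\end{prop}

\textit{Proof:} Put $\sigma=\dim S^e$. In both cases, the bound on $d$ says that
$r\geqslant2(e+1)\sigma$. Take $s=\sigma+n-2$ forms $\l_j$ in general position, such that any
$\sigma$ of the powers $\l_j^e$ form a basis of $S^e$.

For $k\leqslant n-1$, the products of $k$ distinct powers $\l_j^e$ span $S^{ke}$. This follows
by induction: a product of at most $n-2$ of them leaves at least $\sigma$ powers unused, and
these span $S^e$. In particular, the $\l_J^e$ span $S^{(n-1)e}$. Lemma~\ref{interp}:2 now
gives $T_f(L_x)=W$ for general $x$. Since $\frac r2-1\geqslant(e+1)\sigma-1>ne$,
Lemma~\ref{count} applies. \bx

\subsection{Plane curves of even degree}

\begin{prop}\label{even}
If $d\geqslant20$ is even and prime to $3$, then $\M_{3,d}$ is rational.
\end{prop}

\textit{Proof:} Here $e=2$ and $r\geqslant18$, so Lemma~\ref{interp}:2 applies with $s=4$.
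Let $\l_1,\l_2,\l_3$ be a basis of $E$, and $\l_4=\l_1+\l_2+\l_3$. In view of
Lemma~\ref{count}, it suffices to show that the ideal $I$ generated by the $\l_i^2\l_j^2$,
$1\leqslant i<j\leqslant4$, contains $S^6$.

Every monomial of degree $6$ in $\l_1,\l_2,\l_3$ is divisible by a square. By symmetry it is
enough to show that $\l_1^2S^4\subset I$. This follows if multiplication by $\l_4^2$ maps the
part of degree $2$ of $\C[\l_1,\l_2,\l_3]/(\l_2^2,\l_3^2)$ onto the part of degree $4$. The
former has the basis $\l_1^2,\l_1\l_2,\l_1\l_3,\l_2\l_3$, and the latter has $\l_1^2$ times
this basis. In these bases the map is triangular, with ones on the diagonal. \bx

\subsection{Plane curves of odd degree}

Now $W$ is the space of plane cubics, and $\Phi_0$ has to respect the automorphisms of a
cubic.

\begin{prop}\label{odd}
If $d\geqslant11$ is odd and prime to $3$, then $\M_{3,d}$ is rational.
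\end{prop}

\textit{Proof:} We have $e=1$ and $m=(d+3)/2\leqslant d-4$. Take $\l_1,\ldots,\l_4$ in
general position, and $x$ vanishing at none of the six points $p_{ij}$. Set
\[
f_0=\l_1^d+\l_2^d+\l_3^d,\qquad f=f_0+\varepsilon\l_4^d.
\]
By Lemma~\ref{interp}:2 with $s=3$, the image $T_{f_0}(L_x)$ is the $7$-dimensional space $I$
of cubics vanishing at $p_{12}$, $p_{13}$ and $p_{23}$. Choose a subspace $N_0\subset L_x$
that $T_{f_0}$ maps bijectively onto $I$.

For $\{i,j,k\}=\{1,2,3\}$, let $l_i=x^{d-4}\l_j^2\l_k^2\in L_x$. This form is singular at all
of the six points except $p_{i4}$. Hence, by (\ref{T}),
\[
T_f(l_i)=\varepsilon c_i,\qquad\mbox{where }c_i=2\l_i\l_4P_{p_{i4}}(l_i).
\]
The cubic $c_i$ vanishes at $p_{ij}$ and $p_{ik}$. The value of $P_{p_{i4}}(l_i)$ at $p_{jk}$
is $1/d$ times the derivative of $l_i$ at $p_{i4}$ in the direction $p_{jk}$. As $\l_j$ and
$\l_k$ vanish at $p_{jk}$, it equals
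\[
\frac{d-4}{d}\,x(p_{jk})\cdot\big(x^{d-5}\l_j^2\l_k^2\big)(p_{i4})\neq0.
\]
So $c_i(p_{jk})\neq0$, and $I$ together with $c_1,c_2,c_3$ spans $W$. For small
$\varepsilon\neq0$, the same is true with $T_f(N_0)$ in place of $I$. Fix such an
$\varepsilon$. Then $T_f(L_x)=W$.

The kernel $N$ of $T_f$ on $L_x$ has dimension at least $15-10\geqslant3$. Evaluation at the
three members of a general basis of $E^\ast$ therefore maps $N$ onto $\C^3$. Let
$x_1,x_2,x_3$ be the dual basis of $E$. Then the projection of $V$ onto
$Q=\mathrm{span}\{x_1^d,x_2^d,x_3^d\}$ along the other monomials maps $N$ onto $Q$.

Let $w_0=x_1^3+x_2^3+x_3^3+\tau x_1x_2x_3$, with $\tau$ general. The stabiliser of $[w_0]$ in
$\GL(E)$ is the group $H$ generated by the scalars, the permutation matrices and
$\mathrm{diag}(1,\zeta,\zeta^2)$, where $\zeta$ is a primitive cube root of unity
\cite[\S3.1]{dol12}. The projection onto $Q$ commutes with $H$. Since $d$ is odd, we have
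$d=\pm1+3c'$ with $c'$ even, and $W'$ is $E\otimes{\det}^{c'}$ or
$E^\ast\otimes{\det}^{c'}$ according to the sign. Comparing the actions of the generators,
we see that $Q\cong W'$ as $H$-modules. The resulting map $\Phi_0:V\to W'$ satisfies the
hypothesis of Proposition~\ref{reduce}. \bx

\section{Self-dual representations}\label{dual}

For a general group, the subspace $L_x$ has no counterpart over $K$. A self-dual module,
however, has quadratic covariants. For these, the subspace $L$ of Proposition~\ref{crit} can
be found by the theorem of Tsen, Lang and Nagata \cite{lang}, \cite{nagata}: over a field of
transcendence degree $\tau$ over $\C$, any $\rho$ quadratic forms in more than $2^\tau\rho$
variables have a non-trivial common zero. Projecting an intersection of quadrics from a
linear subspace contained in it is a classical way of proving rationality.

\begin{lma}\label{iso}
Let $K$ have transcendence degree $\tau$ over $\C$, and let $B:U\times U\to W$ be a symmetric
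bilinear map of $K$-vector spaces, with $\dim W=\rho$. Suppose that $B_y=y\circ B$ has rank
at least $2\rho^2+2^\tau\rho$ for every non-zero $y\in W^\ast\otimes\bar K$. Then there is a
subspace $L\subset U$ of dimension $\rho$ such that $B(L,L)=0$ and the map
\[
U\to\Hom(L,W),\quad f\mapsto B(\,\cdot\,,f)
\]
is surjective.
\end{lma}

\textit{Proof:} We construct $l_1,\ldots,l_\rho$, with all $B(l_i,l_k)=0$, such that the
$\rho^2$ linear forms $B_y(l_i,\cdot\,)$ are independent, where $y$ runs through a basis of
$W^\ast$. Their span is then the required $L$.

Suppose that $l_1,\ldots,l_j$ have been found, with $0\leqslant j<\rho$. The common kernel
$U_j$ of the $\rho j$ forms obtained so far has codimension $\rho j$. Let
$Z\subset U_j\otimes\bar K$ be the union of the radicals of the forms $B_y|_{U_j}$, for
$y\neq0$. It is a closed cone. Each of these forms has rank at least
$2\rho^2+2^\tau\rho-2\rho j$, and their radicals are parametrised by $\P^{\rho-1}$. So the
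codimension of $Z$ is at least
\[
2\rho^2+2^\tau\rho-2\rho j-(\rho-1)>2^\tau\rho.
\]
As $K$ is infinite, $U_j$ has a subspace of dimension $2^\tau\rho+1$ which meets $Z$ only in
$0$. This subspace contains a vector $l_{j+1}\neq0$ with $B(l_{j+1},l_{j+1})=0$. Since
$l_{j+1}\notin Z$, no form $B_y(l_{j+1},\cdot\,)$ with $y\neq0$ vanishes on $U_j$. Hence the
$\rho$ new forms are independent modulo the previous ones. \bx

We need one more known fact. A simple group has only finitely many irreducible modules on
which its quotient by the kernel fails to act generically freely (see \cite[\S7]{pv},
\cite{gl}).

\begin{prop}\label{fibre}
Let $G$ be a simple group. There are generically free $G$-modules $X_+$ and $X_-$ with the
following property. For all but finitely many faithful irreducible self-dual modules $V$,
the action on $V$ is generically free, and $\C(V)^G$ is purely transcendental over
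$\C(X_+)^G$ or over $\C(X_-)^G$.
\end{prop}

\textit{Proof:} If a module $V$ of this kind exists, the centre $C$ of $G$ acts on it
faithfully by scalars $\pm1$. If $C$ is trivial, let $W'=0$. Otherwise, fix a non-zero module
$W'$ on which the generator of $C$ acts as $-1$. In both cases $C$ acts trivially on
$\Hom(V,W')$.

The module $V$ has a non-degenerate invariant bilinear form, with
$\<v,v'\>=\epsilon\<v',v\>$ for some $\epsilon=\pm1$. We treat the two signs separately. Let
$\theta$ be the highest root of the Lie algebra $\mathfrak g$, and $x_\theta$ a root vector.
The powers $x^k$ with $x\in Gx_\theta$ span an irreducible submodule
$W^\ast\subset S^k\mathfrak g$, of highest weight $k\theta$. Fix $k$ with $(-1)^k=\epsilon$,
so large that $G/C$ acts generically freely on the dual $W$. Then
$X=X_\epsilon=W\oplus W'$ is a generically free $G$-module. It does not depend on $V$, and
neither does $K=\C(X)^G$.

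Symmetrisation maps $S^k\mathfrak g$ into the enveloping algebra, so each $y\in W^\ast$ acts
on $V$. Put $B_y(v,v')=\<yv,v'\>$. This form is symmetric for $y=x^k$, by the choice of $k$,
and hence for all $y\in W^\ast$. We obtain an equivariant symmetric map $B:V\times V\to W$,
and set $q(v)=B(v,v)$.

The points of $\P(W^\ast)$ at which the rank of $B_y$ is minimal form a closed $G$-stable
set. By Borel's fixed point theorem, this set contains $[x_\theta^k]$. If $\l$ is the highest
weight of $V$, then $V$ contains an irreducible module of dimension $\l(\theta^\vee)+1$ for
the subalgebra $\mathfrak{sl}_2$ belonging to $\theta$. Therefore
\begin{equation}\label{rank}
\mathrm{rank}\,B_y\geqslant\l(\theta^\vee)+1-k\qquad\mbox{for all }y\neq0.
\end{equation}
This persists over any extension of $\C$. All coefficients of $\theta^\vee$ in the simple
coroots are positive. So the right hand side of (\ref{rank}) exceeds any given number for
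all but finitely many $V$.

Assume that $\dim V\geqslant\dim W'$. By Lemma~\ref{noname}, applied to the action of $G/C$
on $W$, there is an equivariant rational map $\Phi$ from $W$ to $\Hom(V,W')$ whose generic
value is surjective. Let $U=\ker\Phi(w)\subset V_K$. Restriction to $U$ lowers the rank of
each $B_y$ by at most $2\dim W'$. Hence, for all but finitely many $V$, Lemma~\ref{iso}
provides a subspace $L\subset U$. For $l\in L$ we have
\[
q(f+l)=q(f)+2B(l,f).
\]
Since $A$ is a coset of $U$, the map $f\mapsto B(\,\cdot\,,f)$ sends $A$ onto $\Hom(L,W_K)$.
In particular, $B(\,\cdot\,,f)$ is bijective on $L$ for some $f\in A$. Thus
Proposition~\ref{crit} applies. \bx

\textit{Proof of Theorem~\ref{selfdual}:} By hypothesis and Lemma~\ref{noname}, the fields
$\C(X_\pm)^G$ become rational when some fixed number of variables is adjoined. In
Proposition~\ref{fibre}, the number of variables adjoined is $\dim V-\dim X_\pm$, and this is
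large enough for all but finitely many $V$. This proves the first statement.

Let $G=\G$. Every non-trivial irreducible module is faithful and self-dual. By
Lemma~\ref{g2} and the above, those outside a finite set $\mathcal E$ are generically free
with rational field of invariants. If $V$ has a non-trivial irreducible summand outside
$\mathcal E$, then $\C(V)^G$ is rational by Lemma~\ref{noname}.

Suppose that all irreducible summands of $V$ lie in $\mathcal E$. With finitely many
exceptions for $V$, some $U\in\mathcal E$ then occurs with multiplicity at least $\dim U+3$.
The summand $U^{\dim U}$ is generically free, because $U$ is faithful, and its complement
has dimension at least $21$. So $\C(V)^G$ is rational, by Lemmas~\ref{noname}
and~\ref{g2}. \bx

\end{document}
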